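\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Lattice Points]{Lattice points in large rotated domains with arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\B\subset\R^d$ be any bounded measurable set with the origin in its interior. For $d\ge6$ we prove that, for almost every rotation $\theta$, the lattice point remainder $P_{\B_\theta}(t)$ is at most a constant times the volume of the $1/t$-neighborhood of the boundary of $t\B$. For $d=5$ this holds with an extra factor $t^{\eps}$. Thus every Lipschitz domain has the optimal exponent $d-2$ for almost every rotation, without convexity or curvature assumptions. In the plane we show that the optimal exponent for $C^s$ domains, $1\le s\le2$, is $2/(s+1)$.
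\end{abstract}

\maketitle

\section{Introduction}

For a bounded measurable set $\B\subset\R^d$, the lattice point problem asks for the size of
\begin{equation*}
P_{\B}(t)=\#(t\B\cap\Z^d)-|\B|t^d \quad\textrm{for $t\ge1$}.
\end{equation*}
Let $V(\delta)$ be the volume of the $\delta$-neighborhood of $\partial\B$. Gauss's argument with unit cubes gives
\begin{equation}
P_{\B}(t)=O\big(t^dV(t^{-1})\big). \label{gauss}
\end{equation}
For a Lipschitz domain $V(\delta)=O(\delta)$, so this is $O(t^{d-1})$, which a cube attains. For the unit ball and $d\ge5$ the true order is $t^{d-2}$ (see \cite{kratzel}), and G\"otze~\cite{gotze} proved the same upper bound for all ellipsoids.

The cube has a large remainder because its faces are parallel to lattice hyperplanes. One therefore asks what holds for almost all of the rotated sets $\B_\theta=\theta\B$, $\theta\in SO(d)$. In the plane, Colin de Verdi\`ere~\cite{colin} obtained $O_\theta(t^{2/3})$ for smooth domains of finite type. Brandolini, Colzani, Iosevich, Podkorytov, and Travaglini~\cite{bcipt} obtained the same exponent for every convex domain. Guo~\cite{guo1} lowered it to $2/3-1/3831$ for smooth convex domains of finite type, and in \cite{guo2} he gave a power saving for all smooth convex domains.

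For $d\ge3$ the exponent $d-2+2/(d+1)$ was established for almost every rotation by Randol~\cite{randol} for analytic convex domains, by Colin de Verdi\`ere~\cite{colin} for a class of smooth domains when $d\le7$, and by Iosevich, Sawyer, and Seeger~\cite{iss} for convex domains of finite type. See Varchenko~\cite{varchenko} for the mean over rotations. The best general result that we know of is due to Guo~\cite{guo2}: for smooth convex domains of finite type,
\begin{equation}
P_{\B_\theta}(t)=O_\theta\big(t^{d-2+2/(d+1)-\zeta_d}\big)\quad\textrm{for a.e. $\theta$}, \label{guo}
\end{equation}
where $\zeta_d\asymp d^{-3}$. Much smaller bounds hold for polytopes (Skriganov~\cite{skriganov}).

These results leave two questions open. What is the true exponent for almost every rotation, and how much does it depend on the boundary? We answer both for $d\ge5$. A typical rotation replaces $t^{-1}$ by $t^{-2}$ in \eqref{gauss}, whatever the boundary is.

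\begin{theorem}\label{main}
Let $\B\subset\R^d$ be a bounded measurable set with the origin in its interior. If $d\ge6$, then
\begin{equation*}
P_{\B_\theta}(t)=O_\theta\big(t^dV(t^{-2})\big)\quad\textrm{for a.e. $\theta\in SO(d)$}.
\end{equation*}
If $d=5$, the same holds with an extra factor $t^\eps$, for every $\eps>0$.

In particular, if $\B$ is a Lipschitz domain, then for a.e.\ $\theta$ the remainder is $O_\theta(t^{d-2})$ when $d\ge6$, and $O_{\theta,\eps}(t^{3+\eps})$ when $d=5$.
\end{theorem}

If $V(\delta)=O(\delta^\beta)$ with $0<\beta\le1$, the theorem gives the exponent $d-2\beta$. This is optimal for every such $\beta$, by the example of the ball when $\beta=1$ and by Proposition~\ref{radial} otherwise. We deduce Theorem~\ref{main} from a maximal inequality that holds in all dimensions $d\ge3$. Put $b_3(T)=T^{3/2}$, $b_4(T)=T^2\log(2T)$, and $b_d(T)=T^{d-2}$ for $d\ge5$.

\begin{theorem}\label{technical}
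Let $d\ge3$ and let $\B$ be as in Theorem~\ref{main}. Let $T$ be sufficiently large, $1\le K\le T$, $\delta=(TK)^{-1}$, and $A=V(\delta)/\delta$. There is a function $E$ on $SO(d)$ such that
\begin{equation*}
\sup_{T\le t\le2T}|P_{\B_\theta}(t)|\le CA\big(T^{d-1}K^{-1}+b_d(T)\big)+E(\theta)
\end{equation*}
for every $\theta$, and
\begin{equation*}
\|E\|_{L^2(SO(d))}\le C_\eps A^{1/2}T^{d/2}K^{1/2+\eps}.
\end{equation*}
Here $C$ depends only on $\B$, and $C_\eps$ only on $\B$ and $\eps$.
\end{theorem}

For Lipschitz domains in dimensions three and four, the choice $K=T^{(d-2)/3}$ gives the exponents $5/3+\eps$ and $7/3+\eps$ for almost every rotation. The second is smaller than the exponent in \eqref{guo}.

In low dimensions the regularity of the boundary does affect the answer.

\begin{theorem}\label{lower}
Let $d\ge2$ and $s\ge1$. There are a compact domain $\B\subset\R^d$ with $C^s$ boundary and the origin in its interior, and a constant $C$, such that for a.e.\ $\theta$ and all sufficiently large $T$
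\begin{equation*}
\sup_{1\le t\le T}|P_{\B_\theta}(t)|\ge T^{\frac{d^2}{2(d+s-1)}}(\log T)^{-C}.
\end{equation*}
\end{theorem}

\begin{theorem}\label{plane}
Let $\B$ be a compact planar domain with $C^s$ boundary, $1\le s\le2$, and let $b>3$. Then
\begin{equation*}
P_{\B_\theta}(t)=O_\theta\big(t^{2/(s+1)}\log^b(2t)\big)\quad\textrm{for a.e. $\theta$}.
\end{equation*}
\end{theorem}

For $d=2$ the exponents in these two theorems agree. In particular, Colin de Verdi\`ere's exponent $2/3$ is optimal for $C^2$ domains, so the power saving of \cite{guo1,guo2} does not extend to that class.

Let $\gamma_d$ be the infimum of the exponents that are valid for almost every rotation of every bounded Lipschitz domain in $\R^d$ containing the origin. Our results, together with the example of the ball, give
\begin{equation*}
\gamma_2=1,\qquad \tfrac32\le\gamma_3\le\tfrac53,\qquad 2\le\gamma_4\le\tfrac73,\qquad \gamma_d=d-2\quad(d\ge5).
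\end{equation*}
We have not determined $\gamma_3$ or $\gamma_4$, and we make no progress on the conjectured exponent $1/2$ for smooth planar domains.

The proof of \eqref{guo} uses an asymptotic formula for $\widehat{\chi}_\B$. We use only its $L^2$ norm on annuli. A Mellin transform and an expansion in spherical harmonics separate the set from the lattice. The harmonic of degree zero leads to the lattice point problem for balls. The other harmonics lead to Dirichlet polynomials whose coefficients come from cusp forms, and we must control their supremum over the degree. For large degrees we do this by counting pairs of lattice points. Modularity then carries the bound down to small degrees.

Some ingredients have precedents. Counts of pairs of lattice points on a sphere go back to Venkov, Pall, and Linnik; see \cite{elmv} and Bourgain, Rudnick, and Sarnak~\cite{brs}. Lemma~\ref{hecke} is the classical mean square bound for the coefficients of a cusp form, with its dependence on the weight retained. Lutsko~\cite{lutsko} used Rankin--Selberg estimates for theta series of growing degree to study lattice points on spheres in $\R^3$. Iosevich, Merlo, and Mourgoglou~\cite{imm} placed ripples on a flat piece of boundary to obtain slow average decay of $\widehat{\chi}_\B$. The domains of Theorem~\ref{lower} have a similar shape.

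{\it Notations:} Haar measure on $SO(d)$ and surface measure on $S^{d-1}$ have total mass one. We write $x^\circ=x/|x|$, $\Z^d_*=\Z^d\setminus\{0\}$, and $F_{(a)}=\{x:\dist(x,F)<a\}$, so that $V(\delta)=|(\partial\B)_{(\delta)}|$. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$. We fix a smooth $\rho\ge0$ of integral one supported in the open unit ball, and we put $\rho_\delta(x)=\delta^{-d}\rho(x/\delta)$. By $G_\ell$ we denote the Gegenbauer polynomial of degree $\ell$ and index $(d-2)/2$, normalized by $G_\ell(1)=1$. For noninteger $s$, $C^s$ is the H\"older class. Constants in $\lesssim$, $\gtrsim$, and $\asymp$ may depend on $d$, $\B$, $s$, and an arbitrarily small $\eps>0$, whose value may change from line to line.

{\it Structure of the paper:} In \S\ref{s-smooth} we approximate $\chi_\B$ by smooth functions. The arithmetic estimates occupy \S\ref{s-pairs} and \S\ref{s-theta}, and they are combined in \S\ref{s-sums}. Theorems~\ref{technical} and \ref{main} are proved in \S\ref{s-main}. We assume $d\ge3$ in \S\S\ref{s-smooth}--\ref{s-main}. The examples are constructed in \S\ref{s-lower}, and the planar upper bound is proved in \S\ref{s-plane}. The appendix states the classical results that we use.

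\section{Smoothing the Indicator Function}\label{s-smooth}

Let $\B$ be as in Theorem~\ref{main}. For $0<\delta\le1$ we have
\begin{equation}
\delta\lesssim V(\delta)\quad\textrm{and}\quad V(4\delta)\lesssim V(\delta). \label{doubling}
\end{equation}
The first bound holds because every line parallel to $e_1$ through a fixed small ball about the origin meets $\partial\B$. For the second, take a maximal $2\delta$-separated subset of $\partial\B$. The balls of radius $\delta$ about its points are disjoint, and those of radius $6\delta$ cover $(\partial\B)_{(4\delta)}$.

\begin{lemma}\label{smoothing}
Let $\delta$ be sufficiently small and $A=V(\delta)/\delta$. There are $f^\pm\in C_0^\infty(\R^d)$ with $f^-\le\chi_\B\le f^+$ such that each $f=f^\pm$ has the following properties. The gradient $\nabla f$ is supported in a compact subset of $\R^d\setminus\{0\}$ depending only on $\B$,
\begin{equation}
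\Big|\int f-|\B|\Big|\le A\delta,\qquad \|\nabla f\|_1\lesssim A, \label{bv}
\end{equation}
and, for $\lambda\ge1$,
\begin{equation}
\int_{|\xi|\ge\lambda/2}\big(|\widehat f|^2+|\nabla\widehat f|^2\big)\,d\xi\lesssim A\lambda^{-1}(1+\lambda\delta)^{-5}. \label{energy}
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{smoothing}]
Put $\B^+=\B\cup(\partial\B)_{(\delta)}$, $\B^-=\B\setminus(\partial\B)_{(\delta)}$, and $f^\pm=\chi_{\B^\pm}*\rho_\delta$. Then $f^-\le\chi_\B\le f^+$. Derivatives of $f$ of order $m\ge1$ are $O(\delta^{-m})$ and are supported in $(\partial\B)_{(3\delta)}$. This set stays away from the origin and has volume $O(A\delta)$. That proves every assertion except \eqref{energy}.

Let $g$ be one of $f,x_1f,\ldots,x_df$. Since $A\gtrsim1$,
\begin{equation*}
\|g(\cdot+y)-g\|_2^2\le2\|g\|_\infty\|\nabla g\|_1|y|\lesssim A|y|.
\end{equation*}
Apply Plancherel's theorem and average over $|y|\le1/\lambda$. This bounds $\int_{|\xi|\ge\lambda/2}|\widehat g|^2$ by $O(A/\lambda)$. The third derivatives of $g$ have squared $L^2$ norm $O(A\delta^{-5})$, so the same integral is also $O(A\delta^{-5}\lambda^{-6})$.
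\end{proof}

\section{Pairs of Lattice Points on Two Spheres}\label{s-pairs}

Let $r_d(n)$ be the number of $x\in\Z^d$ with $|x|^2=n$, and let
\begin{equation*}
r_d(a,b,c)=\#\{(x,y)\in\Z^d\times\Z^d:|x|^2=a,\ x\cdot y=b,\ |y|^2=c\}.
\end{equation*}

\begin{lemma}\label{pairs}
For positive integers $a$ and $c$,
\begin{equation*}
\sum_{b\in\Z,\ b^2<ac}r_d(a,b,c)^2\Big(1-\frac{b^2}{ac}\Big)^{1-d/2}\lesssim(ac)^{d-5/2+\eps}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{pairs}]
For all integers $a\ge1$, $b$, and $c\ge0$ we have
\begin{equation}
r_3(a,b,c)\lesssim g^{1/2}(a+c)^\eps,\qquad g=\gcd(a,b,c). \label{ternary}
\end{equation}
If $b^2<ac$ this follows from Lemma~\ref{app-pall}. If $b^2=ac$, then $(a,b,c)=g(p^2,pq,q^2)$ with $p,q$ coprime. Every pair counted is then $(px_0,qx_0)$ with $x_0\in\Z^3$ and $|x_0|^2=g$, so Lemma~\ref{app-squares} applies.

Suppose $d=3$. For a positive integer $D$ we have $\sum_{m^2<D}(1-m^2/D)^{-1/2}\lesssim D^{1/2}$. Indeed, the two extreme terms are at most $D^{1/2}$, and the others can be compared with an integral. Taking $D=ac/g^2$, we bound the sum in the lemma by
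\begin{equation*}
(ac)^\eps\sum_{g\mid\gcd(a,c)}g\,(ac/g^2)^{1/2}\lesssim(ac)^{1/2+\eps}.
\end{equation*}

Now suppose $d\ge4$. It suffices to prove
\begin{equation}
r_d(a,b,c)\lesssim\Delta^{(d-3)/2+\eps}\quad\textrm{if $\Delta=ac-b^2>0$}, \label{rd}
\end{equation}
for then each of the $O((ac)^{1/2})$ terms is $\lesssim(ac)^{d/2-1+\eps}\Delta^{d/2-2}\le(ac)^{d-3+\eps}$. Both sides of \eqref{rd} are invariant under $GL_2(\Z)$-equivalence of binary forms. We may therefore assume that $1\le a\le c$ and $ac\le4\Delta/3$. Separating the last $d-3$ coordinates gives
\begin{equation*}
r_d(a,b,c)=\sum_{u,v\in\Z^{d-3}}r_3(a-|u|^2,\ b-u\cdot v,\ c-|v|^2).
\end{equation*}
There are $O(a^{(d-3)/2})$ possible $u$. We show that each contributes $O(c^{(d-3)/2+\eps})$.

If $|u|^2=a$, then $v$ must satisfy $u\cdot v=b$. There are $O(c^{(d-4)/2})$ such $v$ with $|v|^2\le c$, and each contributes $r_3(c-|v|^2)\lesssim c^{1/2+\eps}$.

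If $|u|^2<a$, the greatest common divisor $g$ of the three arguments divides $a-|u|^2$. So $g\le c$, and $g$ takes $O(c^\eps)$ values. Note that $z^2\equiv w^2\pmod{p^e}$ implies $z\equiv\pm w\pmod{p^{\lceil e/2\rceil}}$. Hence the square roots of a given residue modulo $g$ lie in $O(g^\eps)$ classes to a modulus that is at least $g^{1/2}$. Fixing all but one coordinate of $v$, we find $O(c^{(d-3)/2+\eps}g^{-1/2})$ vectors $v$ with $|v|^2\le c$ and $g\mid c-|v|^2$. Now \eqref{ternary} gives the required bound.
\end{proof}

The next lemma is a large sieve inequality for Gegenbauer polynomials.

\begin{lemma}\label{sieve}
Let $\phi_j\in(0,\pi)$ be $\gamma$-separated, $w_j\in\mathbb C$, and $L\ge1$. Then
\begin{equation*}
\sum_{L\le\ell<2L}\Big|\sum_jw_jG_\ell(\cos\phi_j)\Big|^2\lesssim L^{2-d}(L+\gamma^{-1})\sum_j|w_j|^2(\sin\phi_j)^{2-d}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{sieve}]
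Let $\nu_j$ be the uniform probability measure on $\{u\in S^{d-1}:u_d=\cos\phi_j\}$, which is a sphere of dimension $d-2$ and radius $\sin\phi_j$. Let $\mathcal C(u)$ be the cap about $u$ of angular radius $1/(2L)$, and put $g_j(u)=\nu_j(\mathcal C(u))/|\mathcal C(u)|$. Then $\int g_j=1$ and $0\le g_j\lesssim L(\sin\phi_j)^{2-d}$. At most $1+(L\gamma)^{-1}$ of the $g_j$ are nonzero at any point. Therefore
\begin{equation*}
\Big\|\sum_jw_jg_j\Big\|_2^2\lesssim(L+\gamma^{-1})\sum_j|w_j|^2(\sin\phi_j)^{2-d}.
\end{equation*}

By Lemma~\ref{app-harmonics}(ii), $\int g_j(u)G_\ell(u_d)\,du=m_\ell G_\ell(\cos\phi_j)$, where $m_\ell$ is the mean of $G_\ell(u_d)$ over $\mathcal C(e_d)$. The function $G_\ell(\cos\phi)$ is a trigonometric polynomial of degree $\ell$ whose modulus attains its maximum $1$ at $\phi=0$. Bernstein's inequality gives $G_\ell(\cos\phi)\ge1-\ell^2\phi^2/2$, so $m_\ell\ge1/2$ for $\ell<2L$. The lemma now follows from Bessel's inequality and Lemma~\ref{app-harmonics}(i).
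\end{proof}

By a \emph{shell} we mean a nonempty set of the form
\begin{equation*}
\{k\in\Z^d:|k|^2=n\}\quad\textrm{or}\quad\{k\in(\Z+\tfrac12)^d:|k|^2=n\},\qquad n>0.
\end{equation*}
Shells of the second kind are needed for modular invariance in \S\ref{s-theta}. We denote shells by $\sigma,\sigma'$ and their squared radii by $n,n'$. Thus $4n$ is an integer, and each $n$ belongs to at most two shells. Define
\begin{equation*}
C_\ell(\sigma,\sigma')=(nn')^{(2-d)/4}\sum_{k\in\sigma}\sum_{m\in\sigma'}G_\ell(k^\circ\cdot m^\circ).
\end{equation*}
Write $C_\ell=C_\ell^{\parallel}+C_\ell^*$, where $C_\ell^\parallel$ contains the terms with $k^\circ=\pm m^\circ$.

\begin{proposition}\label{top}
For $L\ge1$ and any two shells,
\begin{equation}
\sum_{L\le\ell<2L}|C_\ell^*(\sigma,\sigma')|^2\lesssim L^{2-d}\big(L+\sqrt{nn'}\big)(nn')^{(d-3)/2+\eps}. \label{nonparallel}
\end{equation}
For $X\ge1$, uniformly in $\ell$,
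\begin{equation}
\sum_{n,n'\le X}|C_\ell^\parallel(\sigma,\sigma')|^2\lesssim X^{1+\eps}. \label{parallel}
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{top}]
Put $a=4n$ and $c=4n'$. At most $r_d(a,b,c)$ pairs $(k,m)$ have $4k\cdot m=b$. For these pairs the angle $\phi_b$ satisfies $\cos\phi_b=b/\sqrt{ac}$, so the angles are $(ac)^{-1/2}$-separated. Lemmas~\ref{sieve} and \ref{pairs} give \eqref{nonparallel}.

If a parallel pair exists, then $a=p^2g$ and $c=q^2g$ with positive integers $p,q,g$ and $\gcd(p,q)=1$. Every parallel pair satisfies $(2k,2m)=(px,\pm qx)$ with $x\in\Z^d$ and $|x|^2=g$. By Lemma~\ref{app-squares}, $|C_\ell^\parallel|^2\lesssim g^\eps(pq)^{2-d}$. Summing over $g\le4X/(pq)$ and then over $p$ and $q$ gives \eqref{parallel}.
\end{proof}

\section{Theta Series of Large Degree}\label{s-theta}

The bound \eqref{nonparallel} is efficient when the degree is at least as large as $n$ and $n'$. The following lemma reduces the general case to this one. For a spherical harmonic $Y$ put
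\begin{equation*}
W_\sigma(Y)=n^{(2-d)/4}\sum_{k\in\sigma}Y(k^\circ).
\end{equation*}

\begin{lemma}\label{hecke}
Let $Y$ be a spherical harmonic of degree $\ell\ge1$, and let $\kappa=\ell+d/2$. For $N\ge1$,
\begin{equation*}
\sum_{n\le N}|W_\sigma(Y)|^2\lesssim\Big(1+\frac N\ell\Big)\sum_\sigma|W_\sigma(Y)|^2e^{-n/\kappa}.
\end{equation*}
The implicit constant depends only on $d$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{hecke}]
Extend $Y$ to a homogeneous harmonic polynomial, and note that $Y(0)=0$. For $z=x+iy$ with $y>0$ define
\begin{gather*}
\vartheta_1(z)=\sum_{k\in\Z^d}Y(k)e^{\pi i|k|^2z},\qquad\vartheta_2(z)=\sum_{k\in\Z^d}(-1)^{k_1+\cdots+k_d}Y(k)e^{\pi i|k|^2z},\\
\vartheta_3(z)=\sum_{k\in(\Z+1/2)^d}Y(k)e^{\pi i|k|^2z}.
\end{gather*}
The substitution $z\mapsto z+1$ interchanges $\vartheta_1$ and $\vartheta_2$ and multiplies $\vartheta_3$ by $e^{\pi id/4}$. By Poisson summation and Lemma~\ref{app-harmonics}(v), $|\vartheta_j(-1/z)|=|z|^\kappa|\vartheta_{j'}(z)|$ for $(j,j')=(1,1),(2,3),(3,2)$. Hence
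\begin{equation*}
\Phi(z)=y^\kappa\big(|\vartheta_1(z)|^2+|\vartheta_2(z)|^2+|\vartheta_3(z)|^2\big)
\end{equation*}
is invariant under $SL_2(\Z)$. Put
\begin{equation*}
I(\eta)=\int_\eta^\infty\int_{-1/2}^{1/2}\Phi(x+iy)\,\frac{dx\,dy}{y^2}.
\end{equation*}
When $\eta=1/2$ the region of integration contains the standard fundamental domain. Lemma~\ref{app-orbit} therefore gives
\begin{equation}
I(\eta)\lesssim(1+\eta^{-1})I(1/2). \label{unfold}
\end{equation}

Let $X$ be a random variable with density $x^{\kappa-2}e^{-x}/\Gamma(\kappa-1)$ on $(0,\infty)$. Parseval's identity on an interval of length two gives
\begin{equation*}
I(\eta)=(2\pi)^{1-\kappa}\Gamma(\kappa-1)\sum_\sigma c_\sigma|W_\sigma(Y)|^2\Pr(X\ge2\pi n\eta),
\end{equation*}
where $c_\sigma=2$ for shells in $\Z^d$ and $c_\sigma=1$ for the others. The first two moments of $X$ are $\kappa-1$ and $\kappa(\kappa-1)$. By the Paley--Zygmund inequality, $\Pr(X\ge(\kappa-1)/2)\ge1/8$. The mean of $e^{X/(2\kappa)}$ is $(1-1/(2\kappa))^{1-\kappa}\le2$, so $\Pr(X\ge\pi n)\le2e^{-n/\kappa}$. Now apply \eqref{unfold} with $\eta=(\kappa-1)/(4\pi N)$.
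\end{proof}

\begin{proposition}\label{meansquare}
For $N\ge1$,
\begin{equation*}
\sum_{n,n'\le N}\Big(\sum_{1\le\ell\le N}|C_\ell(\sigma,\sigma')|^2+\sum_{N<\ell\le N^4}|C_\ell^*(\sigma,\sigma')|^2\Big)\lesssim N^{2+\eps}.
\end{equation*}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{meansquare}]
Split both sums over $\ell$ into $O(\log2N)$ ranges $L\le\ell<2L$. In the second sum $L\ge N$, and by \eqref{nonparallel} each range contributes $O(L^{3-d}N^{d-1+\eps})=O(N^{2+\eps})$.

In the first sum $L\le N$. When either shell is fixed, $C_\ell(\sigma,\sigma')$ is a function of the other shell to which Lemma~\ref{hecke} applies. Using that lemma in each variable, we get
\begin{equation*}
\sum_{n,n'\le N}|C_\ell(\sigma,\sigma')|^2\lesssim\Big(\frac NL\Big)^2\sum_{\sigma,\sigma'}|C_\ell(\sigma,\sigma')|^2e^{-(n+n')/(2L+d)}.
\end{equation*}
Sum the double series on the right over $L\le\ell<2L$. By \eqref{parallel} the terms $C_\ell^\parallel$ contribute $O(L\cdot L^{1+\eps})$. By \eqref{nonparallel} the terms $C_\ell^*$ contribute
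\begin{equation*}
\lesssim L^{2-d}\sum_{\sigma,\sigma'}\big(L+\sqrt{nn'}\big)(nn')^{(d-3)/2+\eps}e^{-(n+n')/(2L+d)}\lesssim L^{2+\eps}.
\end{equation*}
So each range again contributes $O(N^{2+\eps})$.
\end{proof}

\section{A Mean Value Estimate for Exponential Sums}\label{s-sums}

Let $N\ge1$ and $\mathcal K=\{k\in\Z^d:N/64\le|k|^2\le N\}$. In this section we study the sums
\begin{equation*}
S_\ell(\tau)=\sum_{k,m\in\mathcal K}G_\ell(k^\circ\cdot m^\circ)\,(|k|/|m|)^{i\tau},\qquad\tau\in\R.
\end{equation*}
They are nonnegative by Lemma~\ref{app-harmonics}(iii). Put $S(\tau)=\sup_{\ell\ge1}S_\ell(\tau)$. The trivial bound is $S(\tau)\lesssim N^d$.

\begin{proposition}\label{sums}
For $\lambda\ge1$,
\begin{equation*}
\int_\R S(\tau)\,\frac{\lambda\,d\tau}{\lambda^2+\tau^2}\lesssim N^{(d+1)/2+\eps}\Big(1+\frac N\lambda\Big)^{1/2}.
\end{equation*}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{sums}]
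Let $S_\ell^*$ be the part of $S_\ell$ with $k^\circ\ne\pm m^\circ$. The remaining pairs consist of two multiples of one vector $x\in\Z^d_*$. Their number is $\lesssim\sum_{0<|x|^2\le N}N|x|^{-2}\lesssim N^{d/2}$.

The angle $\phi$ between nonparallel $k,m\in\mathcal K$ satisfies $\sin\phi\ge1/N$. For $\ell>N^4$, Lemma~\ref{app-harmonics}(iv) gives $S_\ell^*\lesssim N^{d-3(d-2)/2}\le N^{d/2}$. Consequently
\begin{equation}
S(\tau)^2\lesssim N^d+\sum_{1\le\ell\le N}S_\ell(\tau)^2+\sum_{N<\ell\le N^4}|S_\ell^*(\tau)|^2. \label{sup}
\end{equation}

We have
\begin{equation*}
S_\ell(\tau)=\sum_{\sigma,\sigma'\subset\mathcal K}(nn')^{(d-2)/4}C_\ell(\sigma,\sigma')\,(n/n')^{i\tau/2},
\end{equation*}
and the same formula relates $S_\ell^*$ to $C_\ell^*$. If every interval of length $1/\lambda$ contains at most $J$ of the real numbers $u_j$, counted with multiplicity, then
\begin{equation*}
\int_\R\Big|\sum_ja_je^{i\tau u_j}\Big|^2\frac{\lambda\,d\tau}{\lambda^2+\tau^2}=\pi\sum_{j,j'}a_j\overline{a_{j'}}e^{-\lambda|u_j-u_{j'}|}\lesssim J\sum_j|a_j|^2.
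\end{equation*}
For the numbers $\frac12\log(n/n')$ we may take $J\lesssim N(1+N/\lambda)$, as one sees by fixing $n'$. Hence \eqref{sup} and Proposition~\ref{meansquare} give
\begin{equation*}
\int_\R S(\tau)^2\frac{\lambda\,d\tau}{\lambda^2+\tau^2}\lesssim N^d+N\Big(1+\frac N\lambda\Big)N^{d-2}N^{2+\eps}.
\end{equation*}
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{technical} and \ref{main}}\label{s-main}

We first convert Proposition~\ref{sums} into a maximal inequality. Write $\|h\|_{H^1}^2=\|h\|_2^2+\|\nabla h\|_2^2$.

\begin{lemma}\label{maximal}
Let $T,M\ge1$ and $\lambda=TM$. Suppose that $h$ is smooth, is supported in $\lambda/2\le|\xi|\le2\lambda$, and has mean zero on every sphere about the origin. Then
\begin{equation*}
\int_{SO(d)}\sup_{T\le t\le2T}\Big|\sum_{k\in\Z^d}h(t\theta^{-1}k)\Big|^2d\theta\lesssim\lambda^{1-d}M^{d+1+\eps}\Big(1+\frac MT\Big)^{1/2}\|h\|_{H^1}^2.
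\end{equation*}
\end{lemma}

We derive the two theorems from this lemma and then prove it.

\begin{proof}[Proof of Theorem \ref{technical}]
Let $f$ be one of the functions $f^\pm$ of Lemma~\ref{smoothing}, and put
\begin{equation*}
R_f(t,\theta)=\sum_{x\in\Z^d}f(\theta^{-1}x/t)-t^d\int f.
\end{equation*}
Since $f^-\le\chi_\B\le f^+$, \eqref{bv} gives
\begin{equation*}
|P_{\B_\theta}(t)|\le At^d\delta+|R_{f^+}(t,\theta)|+|R_{f^-}(t,\theta)|.
\end{equation*}
For $T\le t\le2T$ the first term is $O(AT^{d-1}K^{-1})$.

Let $f_0(x)=F(|x|)$ be the average of $f$ over all rotations, and let $f_1=f-f_0$. Let $\mathcal U$ be the closed unit ball. Then $f_0=-\int_0^\infty F'(r)\chi_{r\mathcal U}\,dr$. By Lemma~\ref{smoothing}, $F'$ is supported in a fixed compact subset of $(0,\infty)$ and $\int|F'|\lesssim A$. Lemma~\ref{app-squares} now yields
\begin{equation*}
R_{f_0}(t,\theta)=-\int_0^\infty F'(r)P_{\mathcal U}(tr)\,dr=O\big(A\,b_d(T)\big).
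\end{equation*}

It remains to estimate $R_{f_1}$. The function $\widehat{f_1}$ vanishes at the origin and has mean zero on every sphere about the origin. Choose a smooth radial $\varphi$ supported in $1/2\le|\xi|\le2$ with $\sum_{j\ge0}\varphi(2^{-j}\xi)=1$ for $|\xi|\ge1$. For $M=1,2,4,\ldots$ put $h_M(\xi)=\widehat{f_1}(\xi)\varphi(\xi/(TM))$. By Poisson summation,
\begin{equation*}
R_{f_1}(t,\theta)=t^d\sum_M\sum_{k\in\Z^d}h_M(t\theta^{-1}k)\quad\textrm{for $T\le t\le2T$}.
\end{equation*}
Averaging over rotations does not increase the $H^1$ norm, so \eqref{energy} gives
\begin{equation*}
\|h_M\|_{H^1}^2\lesssim A(TM)^{-1}(1+M/K)^{-5}.
\end{equation*}
Applying Lemma~\ref{maximal} and using $K\le T$, we obtain
\begin{equation*}
\Big\|\sup_{T\le t\le2T}|R_{f_1}(t,\cdot)|\Big\|_2\lesssim A^{1/2}T^{d/2}\sum_M\frac{M^{1/2+\eps}}{(1+M/K)^2}\lesssim A^{1/2}T^{d/2}K^{1/2+\eps}.
\end{equation*}
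We take for $E$ the sum of these suprema for $f=f^+$ and $f=f^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem~\ref{technical} with $K=T=2^j$, and call the resulting function $E_j$. Put $H_j=T^dV(T^{-2})=AT^{d-2}$. Since $A\gtrsim1$ and $d\ge5$,
\begin{equation*}
\sup_{T\le t\le2T}|P_{\B_\theta}(t)|\lesssim H_j+E_j(\theta),\qquad\|E_j\|_2\lesssim2^{j((5-d)/2+\eps)}H_j.
\end{equation*}
If $d\ge6$, the series $\sum_jE_j/H_j$ converges in $L^2$. Hence $E_j(\theta)=O_\theta(H_j)$ for a.e.\ $\theta$. If $d=5$, the same argument applies to $\sum_j2^{-2j\eps}E_j/H_j$. Finally, \eqref{doubling} gives $H_j\lesssim t^dV(t^{-2})$ for $T\le t\le2T$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{maximal}]
For $T\le t\le2T$ only vectors with $M/4\le|k|\le2M$ contribute. They form the set $\mathcal K$ of \S\ref{s-sums} with $N=4M^2$. Define
\begin{equation*}
g_\tau(u)=\int_0^\infty h(ru)r^{-i\tau}\,\frac{dr}r,\qquad u\in S^{d-1}.
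\end{equation*}
Plancherel's theorem in the variable $\log r$, applied to $h$ and to $r\partial_rh$, gives
\begin{equation}
\int_\R(1+\tau^2/\lambda^2)\|g_\tau\|_2^2\,d\tau\lesssim\lambda^{-d}\|h\|_{H^1}^2. \label{plancherel}
\end{equation}
By Mellin inversion,
\begin{equation*}
\sum_{k\in\mathcal K}h(t\theta^{-1}k)=\frac1{2\pi}\int_\R t^{i\tau}D(\tau,\theta)\,d\tau,\qquad D(\tau,\theta)=\sum_{k\in\mathcal K}|k|^{i\tau}g_\tau(\theta^{-1}k^\circ).
\end{equation*}
The supremum over $t$ is therefore at most $\int|D(\tau,\theta)|\,d\tau$.

Let $g_{\tau,\ell}$ be the component of $g_\tau$ of degree $\ell$. By hypothesis $g_{\tau,0}=0$, so Lemma~\ref{app-harmonics}(iii) gives
\begin{equation*}
\int_{SO(d)}|D(\tau,\theta)|^2d\theta=\sum_{\ell\ge1}\|g_{\tau,\ell}\|_2^2\,S_\ell(\tau)\le\|g_\tau\|_2^2\,S(\tau).
\end{equation*}
By the inequalities of Minkowski and Cauchy--Schwarz, the left side in the lemma is at most
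\begin{equation*}
\Big(\int_\R\|g_\tau\|_2S(\tau)^{1/2}d\tau\Big)^2\le\int_\R\Big(1+\frac{\tau^2}{\lambda^2}\Big)\|g_\tau\|_2^2\,d\tau\cdot\lambda\int_\R S(\tau)\frac{\lambda\,d\tau}{\lambda^2+\tau^2}.
\end{equation*}
Now use \eqref{plancherel} and Proposition~\ref{sums}, noting that $N/\lambda=4M/T$.
\end{proof}

\begin{remark}
Suppose $V(\delta)\lesssim\delta^\beta$ and take $K=T$. Then $\|E\|_2\lesssim T^{(d+3)/2-\beta+\eps}$. So for $d=5$ and $\beta<1$ the remainder is $O_\theta(t^{5-2\beta})$ for a.e.\ $\theta$, with no loss of $t^\eps$. For $d=4$ and $\beta\le1/2$ it is $O_\theta(t^{4-2\beta+\eps})$, and this exponent is optimal by Proposition~\ref{radial}.
\end{remark}

\section{Domains with a Large Remainder}\label{s-lower}

We first show that Theorem~\ref{main} is sharp for fractal boundaries.

\begin{proposition}\label{radial}
Let $d\ge4$ and $0<\beta<1$. There is a bounded rotation invariant Borel set $\B\subset\R^d$, with the origin in its interior, such that $V(\delta)\lesssim\delta^\beta$ for $0<\delta\le1$ and
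\begin{equation*}
\limsup_{t\to\infty}t^{2\beta-d}|P_\B(t)|>0.
\end{equation*}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{radial}]
Put $x_j=\pi-4\sum_{i\ge j}2^{-i\beta}$, and choose $j_0\ge1$ with $x_{j_0}>2$. For $j\ge j_0$ let $U_j$ be the union of the intervals $[a,a+2^{-j}/3)$ with $a\in2^{-j}\Z\cap[x_j,x_j+2^{-j\beta}]$. All these intervals have disjoint closures. Define
\begin{equation*}
U=[0,4/3)\cup\bigcup_{j\ge j_0}U_j,\qquad\B=\{x:|x|^2\in U\}.
\end{equation*}
Then
\begin{equation*}
V(\delta)\lesssim\delta+\delta\sum_{2^j\le1/\delta}2^{j(1-\beta)}+\sum_{2^j>1/\delta}2^{-j\beta}\lesssim\delta^\beta.
\end{equation*}

Let $t_j=2^{j/2}$. The numbers $|k|^2/t_j^2$, $k\in\Z^d_*$, are dyadic rationals. The only positive dyadic rationals in $\partial U$ are the left endpoints $a$. As $t$ increases past $t_j$, the lattice points corresponding to these endpoints leave $t\B$, and no lattice point enters. The endpoints in $U_j$ correspond to $\asymp2^{j(1-\beta)}$ consecutive values $|k|^2\asymp2^j$. By Lemma~\ref{app-squares}, $P_\B$ has a jump of size $\gtrsim2^{j(1-\beta)}2^{j(d/2-1)}=t_j^{d-2\beta}$ at $t_j$ for all large $j$.
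\end{proof}

For Theorem~\ref{lower} we attach rows of equally spaced bumps to a flat face. For a typical rotation some family of lattice hyperplanes is nearly parallel to the face. We choose the dilation so that the bumps in a row are spaced exactly as these hyperplanes are along that row. Many rows then fall entirely between hyperplanes, and they add volume without adding lattice points.

\begin{proof}[Proof of Theorem \ref{lower}]
Write $x=(x',x_d)$. Throughout, $j\ge j_0$, where $j_0$ is large in terms of $d$ and $s$.

{\bf Step 1.} We construct a random domain. Let $\B_0\subset\{x_d\le1\}$ be a smooth convex body, with the origin in its interior, whose boundary contains $[-1,1]^{d-1}\times\{1\}$. Fix a nonzero smooth function $0\le\psi\le1$ supported in the unit ball of $\R^{d-1}$. For each $j$ put
\begin{equation*}
\mu=2^j,\qquad Q=j\mu^{(s-1)/d},\qquad w=j^{-3}\mu^{-1},\qquad h=j^{-3s-d-3}\mu^{-s}.
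\end{equation*}
The \emph{bumps} of level $j$ are the functions $h\psi((x'-z')/w)$ with
\begin{equation*}
z'=\Big(\frac1j+\frac{m_1}\mu,\frac{m_2}\mu,\ldots,\frac{m_{d-1}}\mu\Big),\qquad0\le m_1\le\frac\mu{4j^2},\quad0\le m_2,\ldots,m_{d-1}<\frac\mu2,
\end{equation*}
where the $m_i$ are integers. The bumps of all levels have disjoint supports. A \emph{row} consists of the bumps of one level with given $m_2,\ldots,m_{d-1}$. There are $(\mu/2)^{d-2}$ rows of level $j$.

Multiply the bumps in each row $R$ by a number $X_R$, where the $X_R$ are independent and uniformly distributed in $[0,1]$. Let $g$ be the sum of all the resulting functions. Level $j$ contributes $O(hw^{-s})=O(j^{-d-3})$ to the $C^s$ norm of $g$. Hence
\begin{equation*}
\B=\B_0\cup\{x:1<x_d\le1+g(x')\}
\end{equation*}
is always a compact domain with $C^s$ boundary.

{\bf Step 2.} We choose the hyperplanes. By Minkowski's theorem, for each $\theta$ there is $k\in\Z^d_*$ such that $\xi=\theta^{-1}k$ satisfies
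\begin{equation}
|\xi_1|,\ldots,|\xi_{d-1}|\le Q^{-1},\qquad|\xi_d|\le Q^{d-1}. \label{box}
\end{equation}
The set of $\theta$ for which some such $\xi$ has $|\xi_1|<j^{-2}Q^{-1}$ has measure
\begin{equation*}
\lesssim\sum_{0<|k|\le2Q^{d-1}}j^{-2}Q^{1-d}|k|^{1-d}\lesssim j^{-2}.
\end{equation*}
By the Borel--Cantelli lemma, for a.e.\ $\theta$ and all large $j$ we may choose $\xi$ with \eqref{box} and $\xi_1\ge j^{-2}Q^{-1}$. Fix such $\theta$, $j$, and $\xi$. Since $|\xi|\ge1$ and $Q\ge j$, we have $|\xi_d|\ge1/2$.

{\bf Step 3.} We choose the dilation. Put $t_0=\mu/\xi_1$, so that $\mu Q\le t_0\le j^2\mu Q$, and let $t_0\le t\le t_0+4$. For a row $R$ of level $j$ let $z_R=(z',1)$, where $z'$ is the center of its bump with $m_1=0$. Call $R$ \emph{empty} at $t$ if $t\xi\cdot z_R\in(0.4,0.6)+\Z$. Since $|\xi\cdot z_R|\ge1/4$, each row is empty for at least one tenth of the $t$ in our interval. So there is a $t$ at which the number $n$ of empty rows is at least $(\mu/2)^{d-2}/10$. This $t$ does not depend on the $X_R$. The condition is open, so we may take $t$ rational.

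Along a row, the value of $t\xi\cdot(z',1)$ changes modulo one by at most
\begin{equation*}
(t-t_0)\xi_1m_1/\mu\le j^{-2}\le0.1.
\end{equation*}
Over the region under one bump, $t\xi\cdot y$ differs from $t\xi\cdot(z',1)$ by at most
\begin{equation*}
t\big(|\xi'|w+|\xi_d|h\big)\lesssim j^2\mu w+j^2\mu Q^dh\lesssim j^{-1},
\end{equation*}
which is less than $0.1$. Thus $t\xi\cdot y\notin\Z$ at every point $y$ under a bump of an empty row. But $t\theta y\in\Z^d$ implies $t\xi\cdot y=k\cdot t\theta y\in\Z$. So an empty row adds no lattice point to $t\B_\theta$, whatever the value of $X_R$.

{\bf Step 4.} Condition on all the $X_R$ except those of the $n$ empty rows of level $j$. By Step 3,
\begin{equation*}
P_{\B_\theta}(t)=\mathrm{const}-v\sum_{R\ \mathrm{empty}}X_R,\qquad v\gtrsim(\mu Q)^d\,\mu j^{-2}\,hw^{d-1}\gtrsim j^{-C_1}\mu,
\end{equation*}
where $C_1$ depends only on $d$ and $s$. A sum of $n$ independent uniform variables has density $O(n^{-1/2})$. This is clear for $n=1$, and for $n\ge2$ it follows from $\int_\R|\sin u/u|^n\,du\lesssim n^{-1/2}$. Hence, with probability $1-O(j^{-2})$,
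\begin{equation*}
|P_{\B_\theta}(t)|\ge j^{-2}vn^{1/2}\gtrsim j^{-C_1-2}\,2^{jd/2}.
\end{equation*}

Also $t\le T_j:=2j^3\,2^{j(d+s-1)/d}$. Apply the Borel--Cantelli lemma, and then Fubini's theorem to the supremum over rational $t\le T_j$. We find a choice of the $X_R$ such that
\begin{equation*}
\sup_{1\le t\le T_j}|P_{\B_\theta}(t)|\gtrsim j^{-C_1-2}\,2^{jd/2}
\end{equation*}
for a.e.\ $\theta$ and all large $j$. Since $T_{j+1}\lesssim T_j$, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{plane}}\label{s-plane}

The case $s=1$ follows from \eqref{gauss}, so let $1<s\le2$. For large $T$ put $n=\lceil T^{2/(s+1)}\rceil$. Divide each component of $\partial\B$ into $n$ arcs of equal length. The chords form the boundary $\Gamma$ of a polygonal domain $\Pi$. Each arc lies within $\delta=C_2n^{-s}$ of its chord, for a suitable constant $C_2$. Hence $\chi_\B=\chi_\Pi$ outside $\Gamma_{(\delta)}$.

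Let $\nu$ be arc length measure on $\Gamma$. Choose $\phi\in C_0^\infty(\R^2)$ with $\phi\ge0$ and $\phi(x)\ge1$ for $|x|\le3$, and put $\phi_\delta(x)=\delta^{-2}\phi(x/\delta)$. Then $\delta\,\nu*\phi_\delta\ge1$ on $\Gamma_{(2\delta)}$. So the functions
\begin{equation*}
f^\pm=\chi_\Pi*\rho_\delta\pm\delta\,\nu*\phi_\delta
\end{equation*}
satisfy $f^-\le\chi_\B\le f^+$ and $\int f^\pm=|\B|+O(\delta)$. Let $u_i$ be the unit directions of the $O(n)$ chords. The Gauss--Green formula and integration along each chord give
\begin{equation*}
|\widehat{f^\pm}(\xi)|\lesssim\frac1{|\xi|(1+\delta|\xi|)}\sum_i\min\big(1,|\xi\cdot u_i|^{-1}\big).
\end{equation*}
By Poisson summation, for $T\le t\le2T$,
\begin{equation*}
|P_{\B_\theta}(t)|\lesssim T^2\delta+\sum_{k\in\Z^2_*}\frac T{|k|(1+\delta T|k|)}\sum_i\min\big(1,|Tk\cdot\theta u_i|^{-1}\big).
\end{equation*}
The integral of each minimum over $\theta$ is $O((T|k|)^{-1}\log(2T|k|))$. Since $T^2\delta\asymp n$, the integral of the right side is
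\begin{equation*}
\lesssim n+n\sum_{k\in\Z^2_*}\frac{\log(2T|k|)}{|k|^2(1+\delta T|k|)}\lesssim T^{2/(s+1)}\log^2T.
\end{equation*}
Divide by $T^{2/(s+1)}\log^bT$ and sum over $T=2^j$. For $b>3$ the series converges in $L^1(SO(2))$, so its terms are bounded for a.e.\ $\theta$. \qed

\appendix
\section{Some Classical Results}

The first lemma collects facts on spherical harmonics. See \cite[Chapter IV]{steinweiss}, and \cite[\S7.33]{szego} for (iv). Part (iii) is a consequence of (ii).

\begin{lemma}\label{app-harmonics}
Let $d\ge3$, and let $Y$ be a homogeneous harmonic polynomial of degree $\ell$ on $\R^d$.
\begin{enumerate}[\upshape(i)]
\item The functions $G_\ell(u_d)$ are orthogonal on $S^{d-1}$, with squared norms $\asymp(1+\ell)^{2-d}$.
\item For $u\in S^{d-1}$, the mean of $Y$ over $\{v\in S^{d-1}:u\cdot v=\cos\phi\}$ is $G_\ell(\cos\phi)Y(u)$.
\item If $g\in C^\infty(S^{d-1})$ has components $g_\ell$ of degree $\ell$, then for $u,v\in S^{d-1}$
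\begin{equation*}
\int_{SO(d)}g(\theta^{-1}u)\overline{g(\theta^{-1}v)}\,d\theta=\sum_{\ell\ge0}\|g_\ell\|_2^2\,G_\ell(u\cdot v).
\end{equation*}
\item $|G_\ell(\cos\phi)|\le1$, and $G_\ell(\cos\phi)\lesssim(\ell\sin\phi)^{-(d-2)/2}$ for $\ell\ge1$ and $0<\phi<\pi$.
\item If $\operatorname{Im}z>0$, the Fourier transform of $Y(x)e^{\pi i|x|^2z}$ is
\begin{equation*}
i^{-\ell}(z/i)^{-\ell-d/2}\,Y(\xi)\,e^{-\pi i|\xi|^2/z}.
\end{equation*}
\end{enumerate}
\end{lemma}

For the next lemma see \cite{grosswald} and \cite{kratzel}.

\begin{lemma}\label{app-squares}
Let $d\ge3$. Then $r_d(n)\lesssim n^{d/2-1+\eps}$ for $n\ge1$, and the unit ball $\mathcal U$ satisfies $P_{\mathcal U}(t)\lesssim b_d(t)$ for $t\ge1$. If $d\ge4$ and $n$ is odd, then $r_d(n)\gtrsim n^{d/2-1}$.
\end{lemma}

The following bound of Venkov and Pall is \cite[Proposition 3.4]{elmv}, applied to the sum of three squares.

\begin{lemma}\label{app-pall}
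Let $a,b,c$ be integers with $a,c\ge1$ and $b^2<ac$. If $f^2$ is the largest square dividing $\gcd(a,2b,c)$, then $r_3(a,b,c)\lesssim f\,(a+c)^\eps$.
\end{lemma}

The last lemma is \cite[Lemma 2.10]{iwaniec} for the modular group.

\begin{lemma}\label{app-orbit}
For $\eta>0$, every orbit of $SL_2(\Z)$ in the upper half-plane has $O(1+\eta^{-1})$ points $x+iy$ with $|x|\le1/2$ and $y>\eta$. The implicit constant is absolute.
\end{lemma}

\end{document}
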